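# Cubature on surfaces with one node per three functions, and spherical designs with fewer than (t+1)² points

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed Riemannian surface, the first $D$ Laplace eigenfunctions can be integrated exactly by a positive rule with $(1/3+o(1))D$ nodes. The constant is optimal for generic metrics. Equal weights are possible for every number of nodes above $(2/\pi+o(1))D$. In particular, the two-sphere has $t$-designs with exactly $(t+1)^2$ points for all large $t$.

## 1. Results

Let $M$ be a closed connected smooth Riemannian surface, not necessarily orientable. Let $E_\lambda$ be the span of the Laplace eigenfunctions with eigenvalue at most $\lambda^2$, and put $D(\lambda)=\dim E_\lambda$. A *positive rule* for $E_\lambda$ is an identity
$$\frac1{|M|}\int_M f=\sum_{j=1}^N w_jf(x_j)\qquad(f\in E_\lambda),\qquad w_j>0 .$$
It is a *design* if the weights are equal. Let $N_+(\lambda)$ be the least number of nodes of a positive rule. On the round sphere $S^2$, these spaces are the polynomials of degree at most $t$, and $D=(t+1)^2$.

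**Positive weights.** Each node carries three parameters, so one expects about $D/3$ nodes to suffice. This count goes back to McLaren [14] and is supported by computation [1].

Cantor, D'Amico, Frick and Myzelev [3, Theorem 1.4] reach this count by equivariant topology for spaces with a free symmetry, such as odd functions on $S^2$. Their theorem does not cover the full polynomial spaces. For a general surface, Carathéodory's theorem gives $N_+\le D$. On $S^2$, Gauss product rules use about $t^2/2$ nodes, and the best previous bound I know is $(13/32+o(1))t^2$, due to Cheng and Yu [7]. Steinerberger [16] proved $D\le(4+o(1))N_+$ on every surface and asked whether the true constant is $3$.

**Theorem A.** *On every $M$,*
$$N_+(\lambda)\le\left(\tfrac13+o(1)\right)D(\lambda)\qquad(\lambda\to\infty).$$
*For a residual set of smooth metrics on $M$, also $N_+(\lambda)\ge D(\lambda)/3$ for all $\lambda$. For these metrics, $N_+(\lambda)\sim D(\lambda)/3$.*

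**Equal weights.** Bondarenko, Radchenko and Viazovska [2] proved that spherical designs with $O(D)$ nodes exist. Gariboldi and Gigante [8] extended this to manifolds. The best previous explicit bound I know on $S^2$ is $54t^2$, due to Xu and Xu [18]. They report that $35$ is reachable with computer assistance, and ask for a constant at most $1$ for large $t$.

Chen and Womersley [6] conjectured that $t$-designs with exactly $(t+1)^2$ points exist. This was verified for $t\le100$ in [5]. Hardin and Sloane [9] conjectured that $(1/2+o(1))t^2$ points suffice.

**Theorem B.** *For every $M$ and $\varepsilon>0$ there are $c,\lambda_0>0$ with the following property. For $\lambda\ge\lambda_0$ and every integer $N\ge(2/\pi+\varepsilon)D(\lambda)$, there is a design for $E_\lambda$ with exactly $N$ nodes, at mutual distances at least $cN^{-1/2}$.*

**Corollary.** *The sphere $S^2$ has positive rules of degree $t$ with at most $(1/3+o(1))t^2$ nodes. For all large $t$ it has $t$-designs of every size $N\ge0.637\,t^2$, in particular of size $(t+1)^2$.*

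The proofs give no explicit threshold for $t$. I do not prove the Hardin–Sloane conjecture, the lower bound in Theorem A for the round metric, or the further prediction of [6] that designs exist near extremal point systems.

**Method.** At the scale of one wavelength, $M$ looks flat. We construct configurations whose planar limits are exact and nondegenerate, and correct them by a fixed point argument. The use of weak limits in sampling goes back to Beurling; see [12] for recent work on local Paley–Wiener limits. The division argument in Section 3 is in the spirit of the Horace method [10].

## 2. Local limits

Normalize $|M|=1$. Fix $0<\sigma<\kappa<1$ and put $\delta_0=(\kappa-\sigma)/3$. Let $M_L$ be $M$ with lengths multiplied by $L$. Let $V_L$ be the span of the eigenfunctions of $M_L$ with eigenvalue at most $(2\pi\sigma)^2$. By Weyl's law,
$$\dim V_L\sim\pi\sigma^2L^2 .$$
Constants are independent of $L$. The symbol $o(1)$ refers to $L\to\infty$ and is uniform in $f\in V_L$.

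In Euclidean space, the *spectrum* of $h$ is the support of $\hat h(\xi)=\int h(x)e^{-2\pi i x\cdot\xi}dx$. Let $B_\sigma=\{|\xi|\le\sigma\}$, and let $\mathcal B_\sigma$ be the space of functions on $\mathbb R^2$ of polynomial growth with spectrum in $B_\sigma$. We use two classical facts.

**(P)** If $h$ has polynomial growth and compact spectrum, and vanishes on a lattice coset $z+\Lambda$, then $\sum_{\gamma\in\Lambda^*}e^{2\pi i\gamma\cdot z}\hat h(\cdot+\gamma)=0$. This is Poisson summation.

**(Z)** A nonzero function on $\mathbb R$ of polynomial growth with spectrum in $[-b/2,b/2]$ cannot vanish on a set of density greater than $b$, counting multiplicities. This follows from Jensen's formula.

To form a *local limit*, take a sequence $L\to\infty$ and points $x_L$ converging in $M$ to a point $x_\infty$. Read all objects in normal coordinates of $M_L$ at $x_L$, and pass to a subsequence. Tensors converge smoothly on compact sets and measures converge vaguely. For point sets we take the support of the limiting counting measure.

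Let $\Delta\ge0$ be the Hodge Laplacian of $M_L$ on functions or $1$-forms. For $m\in C_c^\infty(\mathbb R)$ and $1\le R\le L$, the kernel $k$ of $m(R^2\Delta)$ satisfies
$$|\nabla_x^jk(x,z)|\le C_{m,j,A}\,R^{-2-j}\bigl(1+d(x,z)/R\bigr)^{-A}\quad\text{for all }j,A. \tag{1}$$
For $R=1$, its local limit is the kernel of the Fourier multiplier $m(4\pi^2|\xi|^2)$. These are standard consequences of finite propagation speed and elliptic regularity [4], since the surfaces $M_{L/R}$ have uniformly bounded geometry.

Below, $g$ stands for either $f$ or $df$, where $f\in V_L$. Put
$$g^*(x)=\int|g(z)|(1+d(x,z))^{-3}dz .$$
We have $m(\Delta)g=g$ whenever $m=1$ on $[0,(2\pi\sigma)^2]$. Hence
$$|\nabla^jg(z)|\le C_j(1+d(x,z))^3g^*(x). \tag{2}$$
Also $\int g^*d\mu\le C\|g\|_1$ whenever $\mu$ has uniformly bounded mass on unit balls.

By (2), the quotients $g/g^*(x_L)$ have local limits, which we call *normalized limits*. The identities $m(\Delta)g=g$ pass to the limit. So a normalized limit is $O((1+|z|)^3)$ and has the form $f_\infty$, respectively $df_\infty$, with $f_\infty\in\mathcal B_\sigma$.

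We need three definitions.

- A measure on $\mathbb R^2$ is *$\kappa$-exact* if it agrees with Lebesgue measure on Schwartz functions with spectrum in $\{|\xi|<\kappa\}$.
- A family of positive measures $\mu_L$ on $M_L$ is *admissible* if their masses on unit balls are uniformly bounded and all local limits are $\kappa$-exact.
- A family of tensor fields $S_L$ is *slow* if each $\nabla^jS_L$, $j\ge0$, is uniformly bounded and all local limits have spectrum in $B_{\delta_0}$.

Write $\mathcal E_\mu(h)=\int h\,d\mu-\int h$.

**Lemma 1.** *If $\mu_L$ is admissible and $S_L$ is slow, then every scalar contraction $h=S_L\cdot\nabla^jg$ satisfies $|\mathcal E_{\mu_L}(h)|\le o(1)\|g\|_1$.*

*Proof.* Let $k$ be the scalar kernel of $m(\Delta)$, where $m(0)=1$ and $m$ vanishes beyond $(2\pi\delta_0)^2$. Since $\int k(x,z)dx=1$,
$$\mathcal E_{\mu_L}(h)=\int\mathcal E_{\mu_L}\bigl(k(x,\cdot)h\bigr)dx .$$
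The integrand is $o(1)g^*(x)$, uniformly in $x$. Otherwise, divide by $g^*(x_L)$ along a violating sequence and take a local limit, using (1) and (2) to control the tails. The limit is the error of a $\kappa$-exact measure on a Schwartz function with spectrum in $B_{\sigma+2\delta_0}$. This error is zero, a contradiction. ∎

**Lemma 2.** *Let $Z_L\subset M_L$ have boundedly many points in unit balls. Let $S_L$ be tensor fields, uniformly bounded with all derivatives. Suppose no nonzero normalized limit $g$ satisfies $g=0$ and $S\nabla g=0$ on $Z$, where $S,Z$ are the accompanying local limits. Then for large $L$,*
$$\|g\|_1\le C\sum_{y\in Z_L}\bigl(|g(y)|+|S_L\nabla g(y)|\bigr).$$

*Proof.* For each $\eta>0$ there is $R$ such that, for $L\ge R$ and all $x$ and $g$,
$$|g(x)|\le R\sum_{y\in Z_L\cap B(x,R)}\bigl(|g(y)|+|S_L\nabla g(y)|\bigr)+\eta g^*(x).$$
Indeed, counterexamples with $R\to\infty$ would give a normalized limit with vanishing data and $|g(0)|\ge\eta$. Integrate in $x$ and take $\eta$ small. ∎

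**Lemma 3.** *Let $E$ be a finite-dimensional normed space, and let $\ell_1,\dots,\ell_n\in E^*$ satisfy $\|f\|\le C_0\sum|\ell_j(f)|$. If $\mathcal R:[-r,r]^n\to E^*$ is continuous and $\|\mathcal R\|\le r/C_0$, then $\sum w_j\ell_j+\mathcal R(w)=0$ for some $w\in[-r,r]^n$.*

*Proof.* By Hahn–Banach, the convex set $\{w'\in[-r,r]^n:\sum w'_j\ell_j=-\mathcal R(w)\}$ is nonempty for each $w$. This correspondence has closed graph. Apply Kakutani's fixed point theorem. ∎

**Lemma 4.** *If a lattice $\Gamma$ has no nonzero vector in $B_\sigma$, then each set $F=(\theta+\Gamma)\cap B_\sigma$ is contained in the vertex set of a translated fundamental parallelogram of $\Gamma$.*

*Proof.* Distinct points congruent modulo $2\Gamma$ are more than $2\sigma$ apart, so $|F|\le4$. No $p\in\theta+\Gamma$ is a convex combination $\sum t_iq_i$ of points $q_i\in F\setminus\{p\}$, since then
$$\sum t_i|q_i|^2=|p|^2+\sum t_i|q_i-p|^2>\sigma^2 .$$
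Thus $F$ is in convex position and its segments are primitive. By Pick's formula, its triangles have area half the covolume. Four points in convex position whose four triangles have equal areas form a parallelogram. ∎

## 3. A planar rule of critical density

A function *vanishes doubly* at a point if it and its gradient vanish there.

**Proposition 5.** *For $0<\sigma<1$ and $\varepsilon>0$ there is a periodic, discrete, positive, $\sigma$-exact measure whose support has density at most $\pi/3+\varepsilon$, and such that no nonzero $f\in\mathcal B_\sigma$ vanishes doubly on the support.*

We start with the hexagonal lattice, which is exact but degenerate. The functions vanishing doubly on it have three components. We add nodes of very small weight along lines. Each new node imposes two conditions on one of the first two components, and one condition on the third.

*Proof.* An *exponential polynomial* is a finite sum $\sum c_\xi e^{2\pi i\xi\cdot x}$.

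**Step 1: the lattice.** Let $\Gamma$ be generated by
$$\gamma_1=\left(\tfrac{\sqrt3}2,-\tfrac12\right),\qquad\gamma_2=\left(-\tfrac{\sqrt3}2,-\tfrac12\right),\qquad\gamma_3=(0,1).$$
Its dual $\Lambda$ has density $r_0=\sqrt3/2$. Put $S_j(x)=\sin\pi\gamma_j\cdot x$, and define the lens
$$Q(p)=\{\xi:|\xi+p|\le\sigma,\ |\xi-p|\le\sigma\}.$$
Identify $\mathbb R^2$ with $\mathbb C$. Put $p_1^0=r_0e^{i\pi/3}$, $p_2^0=r_0e^{-i\pi/3}$ and $p_3^0=r_0$.

If an exponential polynomial $f\in\mathcal B_\sigma$ vanishes doubly on $\Lambda$, then
$$f=S_2S_3h_1+S_3S_1h_2+S_1S_2h_3, \tag{3}$$
where $h_j$ is an exponential polynomial with spectrum in $Q(p_j^0)$.

To see this, note that (P) gives $\sum c_\xi=0$ and $\sum c_\xi\xi=0$ on each coset of $\Gamma$. By Lemma 4, only cosets meeting $B_\sigma$ in a full parallelogram contribute. The squared lengths of its sides and diagonals lie in $\{1,3\}$. The parallelogram law therefore forces its sides to be unit vectors $\pm\gamma_k,\pm\gamma_l$. The contribution is a multiple of $S_kS_le^{2\pi i\xi\cdot x}$, where the centre $\xi$ lies in $Q((\gamma_k-\gamma_l)/2)$. This proves (3).

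We also need a *division rule*. If an exponential polynomial $h$ with spectrum in $Q(p)$ vanishes on the zero set of $T=\sin\pi(\eta\cdot x-c)$, then $h/T$ is an exponential polynomial with spectrum in $Q(p+\eta/2)$. For the proof, group the frequencies modulo $\mathbb Z\eta$. By independence of characters, each group vanishes on the zero set. Then divide Laurent polynomials in $e^{2\pi i\eta\cdot x}$ and use convexity of $Q(p)$.

**Step 2: shrinking the three lenses together.** For $r\in[r_0,1]$ define $\psi\in(0,\pi/6]$ by $r\sin^2\psi=r_0/4$. Put
$$p_1(r)=re^{2i\psi},\qquad p_2(r)=re^{-2i\psi},\qquad p_3(r)=r .$$
These paths start at the points $p_j^0$. Since $2r\psi'=-\tan\psi$,
$$p_1'=1+i\tan\psi,\qquad p_2'=1-i\tan\psi,\qquad p_3'=\tfrac12(p_1'+p_2').$$

For $j=1,2$, let $e_j$ be a unit vector perpendicular to $p_j'$. The unit lenses $\{|\xi\pm p_j|\le1\}$ and $\{|\xi\pm p_3|\le1\}$ have the same width in direction $e_j$, namely
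$$b(r)=2\sqrt{1-r^2}\cos\psi .$$
Indeed, $e_j$ makes angle $\psi$ with both long axes, and the tips are extreme in this direction because $\sin\psi\le r$. Moreover,
$$b(r)\le\tfrac12\cos\psi+\tfrac{\sqrt3}2\sin\psi=|\gamma_j\cdot e_j|. \tag{4}$$
After division by $\cos\psi$, this inequality reads
$$2\sqrt{1-r^2}\le\tfrac12+\tfrac{\sqrt3}2(4r/r_0-1)^{-1/2}.$$
Equality holds at $r_0$. The left side is concave with initial slope $-2\sqrt3$, and the right side is convex with initial slope $-2/(3\sqrt3)$. This proves (4). Finally,
$$\int_{r_0}^1(|p_1'|+|p_2'|)\,b\,dr=\int_{r_0}^14\sqrt{1-r^2}\,dr=\frac\pi3-\frac{\sqrt3}2. \tag{5}$$

**Step 3: the nodes.** Let $r_k=r_0+k(1-r_0)/n$. For $j=1,2$ and $0\le k<n$, choose $\eta_j^k\in\mathbb Q\Gamma$ close to $\frac{1-r_0}np_j'(r_k)$, and a unit vector $e_j^k\perp\eta_j^k$. Set
$$p_j^{k+1}=p_j^k+\eta_j^k\quad(j=1,2),\qquad p_3^{k+1}=p_3^k+\tfrac12(\eta_1^k+\eta_2^k).$$
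Take $n$ large, then positive numbers $b_k$ slightly below $b(r_k)$, and then sufficiently good rational approximations. Each $p_i^k$ is then within $(1-\sigma)/2$ of $p_i(r_k)$. Since $\sigma<1$, Step 2 gives:

- the three lenses $Q(p_i^n)$ are empty;
- $|\xi\cdot e_j^k|\le b_k/2$ on $Q(p_j^k)\cup Q(p_3^k)$;
- $b_k<|\gamma_j\cdot e_j^k|$;
- $\sum_{j,k}|\eta_j^k|b_k<\pi/3-\sqrt3/2+\varepsilon/2$.

Let $T_j^k=\sin\pi(\eta_j^k\cdot x-c_j^k)$. Its zero set $H_j^k$ is a family of parallel lines. Choose the offsets $c_j^k$ generically, so that no $H_j^k$ meets $\Lambda$, and no point of $\{S_1S_2=0\}$ lies on two of these families.

Take a large even integer $P$ with all $\eta_j^k\in\Gamma/P$. On the torus $\mathbb R^2/P\Lambda$, each line of $H_j^k$ closes up with some length $\ell\ge P$. It crosses $\{S_j=0\}$ in $|\gamma_j\cdot e_j^k|\ell$ points, an even number exceeding $b_k\ell$. Select $2m$ consecutive crossings, where $2m$ is the least even integer exceeding $b_k\ell$.

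Let $Z_j^k$ be the periodic set of all points so selected on $H_j^k$. Its density is at most $|\eta_j^k|(b_k+2/P)$. For large $P$, the set $X=\Lambda\cup\bigcup Z_j^k$ has density at most $\pi/3+\varepsilon$.

**Step 4: uniqueness for exponential polynomials.** Let $f$ be as in (3), and let $j\in\{1,2\}$. We claim that if $f$ vanishes doubly on $Z_j^l$ for all $l<k$, then
$$h_j=h_j^k\prod_{l<k}(T_j^l)^2,\qquad\operatorname{spec}h_j^k\subset Q(p_j^k). \tag{6}$$

Assume (6), and suppose that $f$ also vanishes doubly on $Z_j^k$. On the line of $\{S_j=0\}$ through $z\in Z_j^k$, the function $f$ equals $h_j^k$ times a factor which is nonzero at $z$. Hence $h_j^k$ and its derivative in direction $\gamma_j^\perp$ vanish on $Z_j^k$. By (Z), both vanish on all of $H_j^k$. That direction is transverse to $H_j^k$, so the division rule applies twice. This proves (6) by induction.

Now suppose $f$ vanishes doubly on $X$. Then (6) with $k=n$ gives $h_1=h_2=0$, so $f=S_1S_2h_3$. At each added node exactly one of $S_1,S_2$ vanishes, so $h_3$ vanishes there.

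Inductively, $h_3/\prod_{l<k}T_1^lT_2^l$ has spectrum in $Q(p_3^k)$ and vanishes on $Z_1^k\cup Z_2^k$. By (Z) it vanishes on $H_1^k\cup H_2^k$, so it is divisible by $T_1^kT_2^k$. At $k=n$ we obtain $h_3=0$. Thus $f=0$.

**Step 5: positive null measures.** Let $E$ be the space of real $P\Lambda$-periodic functions in $\mathcal B_\sigma$. We claim that $Z_j^k$, viewed on the torus, carries strictly positive weights which annihilate every $f\in E$ that vanishes doubly on $\Lambda\cup\bigcup_{l<k}Z_j^l$.

For such $f$, the function $h_j^k$ in (6) is periodic, because $P$ is even. On a closed line of $H_j^k$ it is a trigonometric polynomial of degree less than $m$. Let $s_1<\dots<s_{2m}$ be arclength coordinates of the selected points. Every such polynomial $h$ satisfies the Lagrange identity
$$\sum_a\frac{h(s_a)}{\prod_{a'\ne a}\sin(\pi(s_a-s_{a'})/\ell)}=0,$$
whose coefficients alternate in sign.

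The factor relating $f$ to $h_j^k$ also alternates along consecutive crossings. For $j=1$ this follows from $S_2S_3=-(-1)^qS_2^2$ on the line $\gamma_1\cdot x=q\in\mathbb Z$. The case $j=2$ is the same. Dividing the coefficients by these factors gives weights of one sign on each line, which proves the claim.

**Step 6: an exact rule.** List $\Lambda$ and then the sets $Z_j^k$, in order of increasing $k$, as $X_0,X_1,\dots,X_{2n}$. Let $\nu_0\in E^*$ be given by weights $2/\sqrt3$ on $\Lambda$; it equals Lebesgue measure on $E$. For $a\ge1$, let $\nu_a\in E^*$ be given by the weights of Step 5.

Perturb the positions and weights on $X_a$ by a vector $u$. The resulting functional is
$$F_a(u)=\nu_a+A_au+O(|u|^2).$$
The image of $A_a$ is the annihilator of the functions vanishing doubly on $X_a$. By Step 4, these images span $E^*$. By Step 5, for $b\ge1$ we can write $\nu_b=\sum_{a<b}A_au_{ab}$.

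For small $t>0$ and bounded vectors $w_a$, put
$$t_a=t^{1-3^{-a}},\qquad u_a=\frac t{t_a}w_a-\sum_{b>a}\frac{t_b}{t_a}u_{ab}.$$
Then $t_0=1$ and $u_a\to0$ as $t\to0$. Also $t_a|u_a|^2=O(t_{a+1}^2/t_a)=O(t^{1+3^{-a-1}})$. Therefore
$$\sum_at_aF_a(u_a)=\nu_0+t\sum_aA_aw_a+o(t).$$
By Lemma 3, some bounded $w$ makes the right side equal to $\nu_0$. We obtain a positive periodic $\sigma$-exact measure whose nodes are arbitrarily close to those of $X$.

It remains to check uniqueness. For $\theta\in\mathbb R^2$, consider the matrix with entries $e^{2\pi i\gamma\cdot z}(1,\gamma)^{\mathsf T}$. Its rows are indexed by the nodes $z$ on the torus, and its columns by the $\gamma\in\Gamma/P$ with $\theta+\gamma\in B_\sigma$. It is injective for the nodes $X$, by Step 4. Up to translation there are only finitely many column sets, so all these matrices remain injective for nearby nodes.

If $f\in\mathcal B_\sigma$ vanishes doubly on the new nodes, then (P) says that this matrix annihilates $(\hat f(\cdot+\gamma))_\gamma$ near $\theta$. Hence $\hat f=0$. ∎

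## 4. Proof of Theorem A

### The upper bound

Take the measure $\mu$ of Proposition 5 for a bandwidth $\sigma'\in(\kappa,1)$. Cover $M$ by finitely many area-preserving charts $\Phi_a:W_a\to\mathbb R^2$, $1\le a\le A$, whose differentials are very close to isometries and which satisfy $\sum|W_a|\le1+\varepsilon$. Thin neighbourhoods of the triangles of a fine triangulation will do. With a subordinate partition of unity $\chi_a$, put
$$\mu_L=\sum_a\chi_a\cdot(L\Phi_a)^*\mu .$$
This measure has at most $(\pi/3+\varepsilon)(1+\varepsilon+o(1))L^2$ nodes.

Each local limit is a convex combination of images of $\mu$ under nearly isometric, area-preserving affine maps. Thus $\mu_L$ is admissible, and Lemma 1 gives $|\mathcal E_{\mu_L}(f)|\le o(1)\|f\|_1$.

Let $Z_L$ consist of the nodes from each chart $a$ at which $\chi_a\ge1/(2A)$. Their weights $w_y$ are bounded below. Every local limit of $Z_L$ contains a full nearly isometric image of $\operatorname{supp}\mu$. By Proposition 5 and Lemma 2,
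$$\|f\|_1\le C\sum_{y\in Z_L}(|f(y)|+|df(y)|).$$

Move each $y\in Z_L$ to $\exp_y(b_y/w_y)$ and give it weight $w_y+c_y$, with all parameter components bounded by $r$. By (2), the new error is
$$\sum_{y\in Z_L}\bigl(c_yf(y)+df(b_y)\bigr)+\bigl(O(r^2)+o(1)\bigr)\|f\|_1 .$$
For small fixed $r$ and large $L$, Lemma 3 gives an exact positive rule for $V_L$. Since $\dim V_L\sim\pi\sigma^2L^2$, letting $\sigma\to1$ and $\varepsilon\to0$ proves the upper bound.

### The generic lower bound

Fix $N,D$ with $3N<D$. The metrics whose first $D$ eigenvalues are simple form an open dense set [17]. For such a metric write $\Delta\phi_k=z_k\phi_k$, $1\le k<D$, for the nonconstant eigenfunctions. Suppose that a positive measure $\mu$ with $N$ atoms annihilates all these $\phi_k$. We show that $(\mu(\phi_k))_k$ has surjective derivative with respect to conformal changes of metric.

Multiply the metric by $1+t\rho$. Differentiating at $t=0$ gives
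$$(\Delta-z_k)\dot\phi_k=z_k\rho\phi_k+\dot z_k\phi_k.$$
Choose $G_k\perp\phi_k$ with $(\Delta-z_k)G_k=\mu$. Then $\mu(\dot\phi_k)=z_k\int\rho\,\phi_kG_k$. If surjectivity fails, there is a nontrivial relation $\sum c_k\phi_kG_k=0$.

Use normal coordinates at one atom, and let $r$ be the distance to it. Put $F=\sum c_k\phi_k$. If $F$ vanished there to infinite order, so would every $\Delta^mF$, and hence every $c_k\phi_k$. This contradicts strong unique continuation. So $F$ has a nonzero leading Taylor polynomial $F_n$, of some degree $n$.

By the Hadamard parametrix [11, §17.4], modulo $C^{n+1}$ functions, $G_k$ is a fixed nonzero multiple of
$$\log r\sum_m\frac{(-z_k)^mr^{2m}}{4^m\,m!^2}\,a_m(x).$$
Here the sum is finite and sufficiently long, and the $a_m$ are smooth, independent of $k$, and equal to $1$ at the atom. The coefficient of $\log r$ in $\sum c_k\phi_kG_k$ must vanish through degree $n$. Its term of degree $n$ is
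$$\sum_m\frac{r^{2m}}{4^m\,m!^2}(\partial_1^2+\partial_2^2)^mF_n .$$
This operator multiplies $(x_1+ix_2)^a(x_1-ix_2)^b$ by $\sum_m\binom am\binom bm>0$. So the term is nonzero, a contradiction. Surjectivity follows.

Positive probability measures with exactly $N$ atoms form a manifold of dimension $3N-1<D-1$. Fix a compact subset of it. Among the metrics under consideration, those admitting a rule in this subset form a closed set.

Near any such metric, surjectivity and compactness give a finite-dimensional conformal family on which the $D-1$ equations are submersive at all the relevant zeros. The zero set has smaller dimension than the family, so its projection to the family has measure zero. The closed set is therefore nowhere dense. A countable union over compact subsets and over $N,D$ completes the proof. ∎

## 5. Approximate designs with equal weights

A partition of unity changes weights, so it cannot be used to glue designs. Instead we pass between lattices through configurations whose rows slide independently. A *row set* has the form
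$$\bigl\{\bigl(\alpha(m+\phi_j),\,(j+\phi)/\alpha\bigr):m,j\in\mathbb Z\bigr\},\qquad\kappa\le\alpha\le1/\kappa,$$
in orthonormal coordinates, with arbitrary real $\phi,\phi_j$. Its counting measure is $\kappa$-exact: apply Poisson summation first along the rows and then across them.

**Proposition 6.** *There are a nonempty compact set $K\subset M$, an orientable open set $U\supset K$, a smooth function $v:U\to\mathbb R$, and lattices $\Gamma_x\subset T_x^*M$ for $x\notin K$, such that:*

*(a) $\Gamma$ is locally generated by two closed smooth forms, has covolume $1$, and its nonzero elements are longer than $\kappa$;*

*(b) $\kappa<|dv|<1/\kappa$, and $dv$ is a primitive element of $\Gamma$ on $U\setminus K$.*

*Proof.* **Step 1: a core.** On the half-plane $y>0$ put
$$u_2=\tfrac12(x+y^2),\qquad u_1=2y\pm\tfrac12u_2^2 .$$
Then $|du_1\wedge du_2|=1$. Identifying covectors with complex numbers, we have
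$$\tau:=\frac{du_1}{du_2}=\pm u_2+\frac{2y+i}{\frac14+y^2},\qquad|p\,du_2+q\,du_1|^2=\frac{|p+q\tau|^2}{\operatorname{Im}\tau}.$$
The map $\tau$ is a diffeomorphism onto $\{0<\operatorname{Im}\tau<4\}$, and its orientation depends on the sign. For coprime $p,q$, the last quotient is less than $1$ exactly in the corresponding Ford disc.

The *core* is the preimage of the closed curved triangle between the Ford circles at $0,1,\infty$. This triangle has vertices $i$, $(1+i)/2$ and $1+i$, and meets no open Ford disc. So on the core all nonzero elements of $\mathbb Z\,du_1+\mathbb Z\,du_2$ have length at least $1$. On the three sides, respectively, the *side forms* $du_1$, $du_1-du_2$ and $du_2$ have length $1$. At each corner the two side forms are an orthonormal basis of the lattice.

A *cross* is a set $\{\pm\omega,\pm i\omega\}$ with $|\omega|=1$. The side forms define a continuous cross field on the boundary of the core. Traverse the vertices in the order listed. The quotients of the side forms by $du_2$ are $\tau$, $\tau-1$ and $1$, and their arguments change by $-\pi/4$, $-\pi/4$ and $0$. The form $du_2$ has no net rotation. Thus the cross turns by $\pm\pi/2$ around the positively oriented boundary, and both signs occur. Cores can be rescaled to any size without changing the lengths of these forms.

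**Step 2: the outside.** Take a Morse function on $M$. Since $\kappa<1$ is arbitrary, we may change the metric slightly in $C^0$, preserving area, so that it is flat near the critical points.

The differential of the Morse function turns by $\pm2\pi$ around each critical point. Place four disjoint cores of the matching sign in a small flat disc about it. Encode a cross by $\omega^4\in S^1$. The degrees add up, so the boundary crosses extend to a continuous cross field on $\Omega$, the closure of the complement of the cores.

On a neighbourhood of $\Omega$, approximate this cross field by a smooth coframe $(\theta_1,\theta_2)$, defined up to order and signs. We require that $|\theta_1\wedge\theta_2|=1$ and that near each side one member is the side form.

To obtain it, use the two side forms near each corner, the pair $(\omega,i\omega/|\omega|^2)$ near other points of a side with form $\omega$, and any local approximation elsewhere. Average corresponding members by a fine partition of unity, and normalize. Near the sides the determinant is already $1$, by linearity.

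In each side choose a closed subarc, called a *slit*, which avoids the corners. Make the slits so long that, near the closure of the rest of $\partial\Omega$, the coframe consists of two side forms.

**Step 3: making the forms closed.** Choose a maximal $\delta$-separated set $\{z_k\}\subset\Omega$. Choose functions $\chi_k$ supported in $B(z_k,3\delta)$, with $|\nabla^j\chi_k|\le C_j\delta^{-j}$, whose sum is $1$ on the $\delta$-neighbourhood of $\Omega$. In each $B(z_k,\delta/3)$ choose disjoint closed discs $D_{k,1},D_{k,2}$ of radius $\delta/10$.

Subtract from $\chi_kd\theta_i$ a bump form in $D_{k,i}$ with the same integral. The compactly supported Poincaré lemma then gives a $1$-form $\varphi_{k,i}$, supported in $B(z_k,4\delta)$, with
$$\operatorname{supp}(\chi_kd\theta_i-d\varphi_{k,i})\subset D_{k,i},\qquad|\varphi_{k,i}|\le C\delta,\qquad|\nabla\varphi_{k,i}|\le C .$$
Call $D_{k,i}$ *active* if $\chi_kd\theta_i\not\equiv0$; otherwise take $\varphi_{k,i}=0$. Put $\theta_i'=\theta_i-\sum_k\varphi_{k,i}$, matching labels and signs locally. Near $\Omega$, each $\theta_i'$ is closed outside its own active discs. For small $\delta$, each side form is unchanged near its side.

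Let $K$ be the union of the active discs and the closed $4\delta$-neighbourhoods of the slits. Off $K$, let $\Gamma$ be the core lattice on the cores, and $\mathbb Z\theta_1'+\mathbb Z\theta_2'$ on $\Omega$. These definitions agree where they meet.

Near a thickened slit and the active discs meeting it, let $v$ be a primitive of the side form. Near any other active disc $D_{k,i}$, let $v$ be a primitive of $\theta'_{3-i}$. These compact pieces are disjoint and lie in coordinate discs. Small disjoint neighbourhoods of them form $U$.

**Step 4: correcting the covolume.** The function $J=|\theta_1'\wedge\theta_2'|$ extends by $1$ to a smooth function on $M$, and equals the covolume off $K$. It satisfies $|J-1|\le C\delta$ and $|\nabla J|\le C$. Hence $\|J-\bar J\|_{C^{1/2}}\le C\delta^{1/2}$, where $\bar J$ is its mean.

Apply Moser's flow [15], using the gradient of a solution of $\Delta\phi=J-\bar J$. By Schauder estimates, the vector field is $O(\delta^{1/2})$ in $C^1$. We obtain a diffeomorphism, $C^1$-close to the identity, which pulls $J\,dA$ back to $\bar J\,dA$. Pull back all the data, and multiply $\Gamma$ and $v$ by $\bar J^{-1/2}$. The covolume is now $1$, and all errors in lengths can be made arbitrarily small. ∎

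Fix compact sets $K\Subset K_1\Subset K_2\Subset K_3\subset U$, each in the interior of the next. From now on $L^2=N/2$.

**Proposition 7.** *For large $N$ there are sets $Y^+,Y^-\subset M_L$ and $Z\subset Y^+\cap Y^-$ such that:*

*(i) $|Y^+|+|Y^-|=N$, each $Y^\pm$ is $\kappa/2$-separated, and its counting measure is admissible.*

*(ii) A local limit of $Z$ at $x_\infty\notin K_2$ is a translate of the lattice dual to $\Gamma_{x_\infty}$. At $x_\infty\in K_2$, it contains a row set with at most one row removed, with rows parallel to $\ker dv$.*

*(iii) The average $\mu$ of the two counting measures satisfies $|\mathcal E_\mu(f)|\le o(1)\|df\|_1$ on $V_L$.*

*Proof.* **Step 1: integral charts.** Cover $\overline{M\setminus K_1}$ by finitely many small convex balls $W_a\Subset M\setminus K$, such that those meeting $K_3$ lie in $U$. Choose charts $\Phi_a$ on them whose coordinate differentials generate $\Gamma$. Then
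$$\Phi_a=A_{ab}\Phi_b+c_{ab},\qquad v=\ell_a\Phi_a+c_a .$$
Here $A_{ab}\in GL_2(\mathbb Z)$, the covector $\ell_a$ is primitive and integral, and the second identity is used only for balls meeting $K_3$. On overlaps the constants satisfy
$$c_{ad}=A_{ab}c_{bd}+c_{ab},\qquad c_b=\ell_ac_{ab}+c_a .$$
This is a homogeneous linear system with integer coefficients, so its integer solutions form a full lattice in its real solution space. Hence there is a bounded real solution $e=e(L)$ such that $Lc+e$ is integral.

Let $\rho_b$ be a subordinate partition of unity near $\overline{M\setminus K_1}$. Put $\psi_a=\sum_b\rho_be_{ab}$ and $\Phi_a^L=L\Phi_a+\psi_a$. Where $\sum\rho_b=1$ we have $\psi_a=A_{ab}\psi_b+e_{ab}$. So the charts $\Phi_a^L$ have transitions in $GL_2(\mathbb Z)\ltimes\mathbb Z^2$ there.

The functions $\ell_a\psi_a+e_a$ likewise agree on overlaps. Cut off their common value inside $K_1$ and add it to $Lv$. This gives a function $v^L$ on $K_3$, with $v^L-\ell_a\Phi_a^L\in\mathbb Z$ off $K_1$. All these corrections are bounded in every $C^j(M)$.

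**Step 2: the points.** Let
$$Y^0=\{x\notin K_1:\Phi_a^L(x)\in\mathbb Z^2\}.$$
Within $K_3$, its points lie on the curves $\{v^L\in\mathbb Z\}$. Measure length on these curves by $ds/|dv^L|$ in $M_L$. Off $K_1$, consecutive points are then $1+O(1/L)$ apart.

Cut these curves at the points of $Y^0\setminus K_2$. Call a resulting component a *gap* if it meets $K_1$. Each gap is an arc or a circle within bounded distance of $K_2$ in $M_L$. Each has length at least $cL$: an arc joins $K_1$ to the complement of $K_2$, and a circle has curvature $O(1/L)$. There are at least $cL$ gaps, since $v^L$ takes that many integer values on $K_1$.

In each gap, of length $T$ say, replace the old points by a subdivision into $T+O(1)$ equal parts. Call the resulting set $Y$. Its local limits are lattices at $x_\infty\notin K_2$ and row sets at $x_\infty\in K_2$. It is $\kappa/2$-separated for large $L$, since a planar lattice of covolume $1$ is congruent to its dual. For every $C^1$ function $f$,
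$$\Bigl|\sum_Yf-\int f\Bigr|\le C\int\sup_{B(x,C)}\bigl(|df|+|f|/L\bigr)\,dx. \tag{7}$$
To see this, localize by a fixed partition of unity on $M$. Away from $K_2$, compare a Riemann sum with its integral in the chart $\Phi_a^L$, whose Jacobian is $1+O(1/L)$. In $K_3$, do the same along the curves and then in the variable $v^L$.

Taking $f=1$ gives $|Y|=L^2+O(L)$. By changing the number of parts in each gap by a bounded amount, we obtain $Y^-$ with exactly $\lfloor N/2\rfloor$ points. Obtain $Y^+$ by adding one part in a single gap if $N$ is odd, and put $Y^+=Y^-$ otherwise. Let $Z$ be the common points outside that gap.

Then (i) and (ii) hold, and $\mu$ has mass $L^2$. For mean-zero $f$ we have the Poincaré inequality $\|f\|_1\le CL\|df\|_1$. With (2) and (7), it gives
$$|\mathcal E_\mu(f)|\le C\|df\|_1\qquad(f\in V_L). \tag{8}$$

**Step 3: low frequencies.** We improve the constant in (8) to $o(1)$ by a slowly varying displacement. Let $\Pi_R=m(R^2\Delta)$, where $m=1$ near $[0,16\pi^2]$. Then
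$$\|f-\Pi_Rf\|_1\le CR\|df\|_1\qquad(f\in V_L). \tag{9}$$
Indeed, $\Pi_{r/2}-\Pi_r=r^2d^*m_1(r^2\Delta)d$, where $m_1(t)=(m(t/4)-m(t))/t$. By (1), its value on $f$ has norm at most $Cr\|df\|_1$. Sum over $r=R,R/2,\dots$, noting that $\Pi_rf=f$ for $r\le2$.

By Lemma 1, $|\mathcal E_\mu(f)|\le\varepsilon_L\|f\|_1$ with $\varepsilon_L\to0$. Choose $R=R_L\le L$ with $R\to\infty$ and $R\varepsilon_L\to0$. By (8) and Hahn–Banach, there is a uniformly bounded $1$-form $F$ with $\mathcal E_\mu(f)=\int\langle F,df\rangle$ on $V_L$. Regard $G=\Pi_RF$ as a vector field. Then $|\nabla^jG|\le C_jR^{-j}$, and by (9),
$$\int df(G)=\mathcal E_\mu(\Pi_Rf)=\mathcal E_\mu(f)+o(1)\|df\|_1. \tag{10}$$

Move every point $y$ to $\exp_y(-G(y))$, and call the new measure $\mu'$. Local limits are only translated, so (i) and (ii) persist. Fix $r\ge1$, normalize $\|df\|_1=1$, and put $h=\Pi_rf$. Taylor's formula and (1) give
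$$\mathcal E_{\mu'}(h)=\mathcal E_\mu(h)-\int dh(G)\,d\mu+O(1/r).$$
By Lemma 1 and (10), this is $o(1)+O(1/r)$. Lemma 1 and (9) also give $\mathcal E_{\mu'}(f-h)=o(1)$ for fixed $r$. Letting $L\to\infty$ and then $r\to\infty$ proves (iii) for $\mu'$. ∎

## 6. Proof of Theorem B

Each point of $Z$ occurs twice. We separate the two copies along a vector field $s$. Moving the midpoint of a pair changes the error by a multiple of $df$, and changing their separation changes it by a multiple of $\nabla^2f(s,\cdot)$. So we need $s$ such that, in every local limit,
$$df=0\ \text{ and }\ \nabla^2f(s,\cdot)=0\ \text{ on }Z\quad\Longrightarrow\quad df\equiv0. \tag{11}$$
Here $f\in\mathcal B_\sigma$ and $|df|=O((1+|z|)^3)$.

**Lemma 8.** *There is $\beta>0$, depending only on $\sigma$ and $\kappa$, such that (11) holds for $s=(1,\beta)$ and every row set with at most one row removed.*

*Proof.* We first record a one-dimensional estimate. Let $w>0$ satisfy $w(x)\le(1+|x-x'|)^3w(x')$. Let $I$ be an arithmetic progression with step in $[\kappa,1/\kappa]$, with at most one point removed. If $h=O(w)$ has spectrum in $[-\sigma,\sigma]$, then
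$$\sup_{\mathbb R}|h|/w\le C\sup_I(|h|+|h'|)/w. \tag{12}$$
Otherwise, translate counterexamples to points where the left supremum is nearly attained, normalize, and pass to a limit. The limit is nonzero and has zeros of density at least $2\kappa>2\sigma$, counting multiplicities. This contradicts (Z).

Now put $w(z)=(1+|z|)^3$, $\|h\|=\sup|h|/w$ and $H=\|df\|$. Differentiation is bounded in such norms on band-limited functions, in one or two variables, because it is convolution with a Schwartz function.

At the nodes, $\nabla f=0$ and $\partial_x\nabla f=-\beta\,\partial_y\nabla f$. By (12), $\nabla f$ is $O(\beta Hw)$ on each retained row, and hence so is $\partial_x\nabla f$. Applying (12) to $f_x$ on vertical lines gives $\|f_x\|\le C\beta H$.

Take a Schwartz function $\varphi$ with integral $1$ and spectrum in $[-\delta_0,\delta_0]$. Fix a retained row, with nodes $x_k$, and any point $x_0$ on it. Apply Poisson summation to $\partial_x(\varphi(x-x_0)f_y)$ along the row. Since $f_y(x_k)=0$,
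$$0=\sum_k\varphi(x_k-x_0)f_{xy}(x_k)=-\beta\sum_k\varphi(x_k-x_0)f_{yy}(x_k).$$
A second application gives $\int\varphi(x-x_0)f_{yy}\,dx=0$ on the row. Since $\|\partial_xf_{yy}\|\le C\beta H$, it follows that $f_{yy}=O(\beta Hw)$ on the row.

Now (12) on vertical lines gives $\|f_y\|\le C\beta H$. Thus $H\le C\beta H$, and $H=0$ if $\beta$ is small. ∎

In the lattice regions we let $s$ oscillate. Choose $\zeta\in\mathbb C^2$ so that $\zeta\cdot\gamma\ne0$ for all nonzero $\gamma\in\mathbb Z^2$, and
$$\bigl((\zeta\cdot\gamma)/(\zeta\cdot\gamma')\bigr)^2\notin\mathbb R\quad\text{for every basis }\gamma,\gamma'\text{ of }\mathbb Z^2.$$
Almost every $\zeta$ works.

Number the charts of Proposition 7 by $a=1,\dots,A$. Let $\chi_a$ be $\rho_a$ times a smooth nonnegative function vanishing exactly on $K_2$. Let $\chi_0$ equal $1$ on $K_2$ and be supported in the interior of $K_3$. Let $e_1,e_2$ be an orthonormal frame of $M_L$ on $U$ with $dv(e_1)=0$. For small fixed $\delta>0$ put
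$$s=\chi_0(e_1+\beta e_2)+\sum_{a=1}^A\chi_a\operatorname{Re}\bigl(e^{2\pi i\eta_a\cdot\Phi_a^L}\zeta\bigr),\qquad\eta_a=\delta^a(1,\sqrt2).$$
In the $a$-th term, $\zeta$ is regarded as a constant vector field in the chart $\Phi_a^L$. For small $\delta$, the fields $s$, $s\otimes s$ and $q=\frac12\operatorname{div}(s\otimes s)$ are slow.

**Lemma 9.** *For small $\delta$, (11) holds in every local limit of $(Z,s)$.*

*Proof.* If $x_\infty\in K_2$, apply Lemma 8. Otherwise let $a\ge1$ be the least index with $\chi_a(x_\infty)>0$. Use the limiting affine coordinates of that chart, translated so that $Z=\mathbb Z^2$. The disc $B_\sigma$ becomes an ellipse $B$.

In these coordinates $s$ is an exponential polynomial. Its coefficient at $\eta=\eta_a$ is a nonzero multiple of $\zeta$. Its frequencies other than $\pm\eta$ have size at most $C\delta|\eta|$.

Put $\Sigma=\operatorname{supp}\widehat{df}+\mathbb Z^2$. Near $0$, only the term $\gamma=0$ contributes to (P) applied to $df$. So $\Sigma$ misses a disc about $0$ whose radius $r_1>0$ is independent of $\delta$ and of the limit.

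*Claim.* If $\theta\in\Sigma$, then $\theta+\eta-\eta'\in\Sigma$ for some frequency $\eta'\ne\eta$ of $s$.

Suppose not. Apply (P) to $\nabla^2f(s,\cdot)$ near $\theta+\eta$, where only the frequency $\eta$ of $s$ contributes. Together with (P) for $df$, this gives, for $\xi$ near $\theta$,
$$\sum_\gamma(\xi+\gamma)\hat f(\xi+\gamma)=0,\qquad\sum_\gamma\bigl(\zeta\cdot(\xi+\gamma)\bigr)(\xi+\gamma)\hat f(\xi+\gamma)=0. \tag{13}$$
The sums are over those $\gamma$ with $\theta+\gamma\in B$.

By Lemma 4, these points $\theta+\gamma$ are among the four points $x\gamma_1+y\gamma_2$ with $x\in\{x_0,x_0+1\}$ and $y\in\{y_0,y_0+1\}$, for some basis $\gamma_1,\gamma_2$ of $\mathbb Z^2$. Put $z_j=\zeta\cdot\gamma_j$. At $\xi=\theta$, the rows of (13) are equivalent to the functions
$$x,\qquad y,\qquad z_1x^2+z_2xy,\qquad z_1xy+z_2y^2 .$$
On the four points, modulo the span of $x$ and $y$, we have $x^2\equiv-x_0(x_0+1)$ and $y^2\equiv-y_0(y_0+1)$. So these four functions are independent unless
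$$z_1^2x_0(x_0+1)=z_2^2y_0(y_0+1).$$
By the choice of $\zeta$, this equation forces $x_0,y_0\in\{0,-1\}$. Then $\theta\in\mathbb Z^2$, which is impossible for $\theta\in\Sigma$.

Hence the matrix of (13) has a smooth left inverse near $\theta$. It follows that $\theta\notin\Sigma$, a contradiction. This proves the claim.

If $\Sigma$ were nonempty, the claim would give an infinite sequence in $\Sigma$ whose steps are $2\eta$ or $\eta+O(\delta|\eta|)$. The linear flow in direction $(1,\sqrt2)$ on $\mathbb R^2/\mathbb Z^2$ is minimal. So every orbit comes within $r_1/2$ of $0$ before some time depending only on $r_1$. Up to that time, our sequence follows an orbit with error $O(\delta)$. For small $\delta$ it enters the forbidden disc. Thus $\Sigma$ is empty. ∎

*Completion of the proof.* Lemmas 2 and 9 give
$$\|df\|_1\le C_0\Bigl(\sum_{y\in Z}|df(y)|+\sum_{y\in Z'}|\nabla^2f(s(y),\cdot)|\Bigr), \tag{14}$$
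where $Z'=\{y\in Z:|s(y)|\ge c_0\}$ for a small fixed $c_0>0$. The omitted terms total at most $Cc_0\|df\|_1$ by (2), and have been absorbed.

Fix a small $r>0$. Take parameters $c_y\in T_yM_L$ for $y\in Z$ and $b_y\in T_yM_L$ for $y\in Z'$, with components bounded by $\sqrt r$. Set them to zero at all other points. Replace each $y\in Y^\pm$ by
$$x_y^\pm=\exp_y\bigl(\pm r(s(y)+b_y)+r^2(q(y)+c_y)+n_y^\pm\bigr).$$
Here $n_y^-=0$, and the $n_y^+$ are fixed vectors of length at most $r^3$, chosen below. Give every new point weight $1/2$. By Taylor's formula and (2), the error on $f\in V_L$ is
$$\begin{aligned}
&\mathcal E_\mu(f)+\frac r2\Bigl(\sum_{Y^+}-\sum_{Y^-}\Bigr)df(s)+r^2\int\Bigl(df(q)+\tfrac12\nabla^2f(s,s)\Bigr)d\mu\\
&\qquad+r^2\sum_{y\in Z}\bigl(df(c_y)+\nabla^2f(s(y),b_y)\bigr)+O(r^3)\|df\|_1 .
\end{aligned}$$

Each term in the first line is $o(1)\|df\|_1$. For the first, this is Proposition 7(iii). For the second, apply Lemma 1 to $Y^+$ and to $Y^-$. For the third, use Lemma 1 and note that the area integral vanishes by integration by parts.

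After division by $r^2$, the remainder has norm $O(r)+o(1)$, while the parameters range up to $\sqrt r$. Fix $r$ small and then take $N$ large. By (14) and Lemma 3, applied to $V_L$ modulo constants, some choice of parameters makes the error zero. We have a design for $V_L$ with $N$ nodes.

It remains to separate the nodes. For small $r$, we need only consider pairs $x_y^+,x_{y'}^-$ with $d(y,y')<\kappa/4$. Each $y\in Y^+$ has at most one such partner $y'$.

- If $y\in Z'$, then $y'=y$, and the two new points are at least $c_0r/2$ apart.
- If $y\in Z\setminus Z'$, then $y'=y$, and we choose $n_y^+$ so that $|2rs(y)+n_y^+|\ge r^3$.
- If $y\notin Z$, then $y'\notin Z$, and neither new point depends on the parameters. We choose $n_y^+$ to put them at least $r^3/2$ apart.

So the nodes are uniformly separated in $M_L$, that is, $cN^{-1/2}$-separated in $M$.

Finally, $\dim V_L\sim\pi\sigma^2N/2$. Choose $\sigma$ with $2/(\pi\sigma^2)<2/\pi+\varepsilon$. For large $\lambda$ and $N\ge(2/\pi+\varepsilon)D(\lambda)$, we have $\dim V_L\ge D(\lambda)$, and hence $V_L\supset E_\lambda$. This proves Theorem B. ∎
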